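\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\pa}{\partial}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\title{Boundedness and decay for the wave equation on rapidly rotating
black holes in all dimensions $D\ge 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove mode stability, uniform boundedness of energy, integrated local energy decay and polynomial decay for the wave equation on Myers--Perry exteriors in every dimension $D\ge6$, even or odd. The rotation parameters are independent and need only satisfy $|a_i|\le r_+$, where $r_+$ is the horizon radius. No symmetry of the solution is assumed. In place of Whiting's transformation, the proof uses a single monotone current built from the radial potential.
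\end{abstract}

\section{Introduction}
Stability proofs for black holes begin with the wave equation
\begin{equation}\label{WAVE}
\Box_g\phi=0 .
\end{equation}
Dafermos and Rodnianski~\cite{DR} reduced polynomial decay for \eqref{WAVE} to three ingredients:
\begin{enumerate}[(i)]
\item a spacetime bound for the local energy,
\item a family of $r^p$-weighted estimates near null infinity,
\item a bound for the energy which is uniform in time.
\end{enumerate}
Ingredient (ii) depends only on the asymptotics of $g$ and is available in all dimensions~\cite{Mos}. The difficulty lies in (i) and (iii) once the black hole rotates rapidly. Waves can then extract energy from it, and no conservation law prevents exponential growth. Growth does occur after mild changes to the wave operator on Kerr~\cite{SRKG,Mos2}.

For Kerr itself, (i) and (iii) were proven for $|a|<M$ by Dafermos, Rodnianski and Shlapentokh-Rothman~\cite{DRSR}, and the non-linear problem has since been treated in that range~\cite{HKerr,Sze}. This theory rests on mode stability~\cite{Whi,SR}, which was obtained by an integral transformation specific to the confluent Heun equation.

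Much less is known for the higher-dimensional analogues of Kerr, found by Myers and Perry~\cite{MP}. The non-rotating case is treated in~\cite{LM,Sch}. In dimension $D=5$, local energy decay holds for slow rotation~\cite{LMTT}, exponentially growing modes are excluded in~\cite{CPWZ}, and Peters~\cite{Pet} has obtained Price's law assuming the absence of real modes. For $D\ge6$ the radial equation has further singular points, whose number grows with $D$. There is numerical evidence for stability when only one spin is present~\cite{MI,CSY}, but we know of no published proof of mode stability, of (i) or of (iii) for rapid rotation in these dimensions.

In the present paper we prove all three, in every dimension $D\ge 6$, under the assumption
\begin{equation}\label{range}
|a_i|\le r_+,\qquad 1\le i\le \lfloor (D-1)/2\rfloor .
\end{equation}
For $D=4$, this condition describes all Kerr black holes. For $D\ge 6$ and equal spins, it reaches exactly to the onset of the ultraspinning regime~\cite{DFMSE}. The numerically observed thresholds of \emph{gravitational} instability, for one spin and for equal spins, lie inside \eqref{range}~\cite{SY,HS,DHS}.

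\begin{theorem}\label{T1}
Let $g$ be a Myers--Perry metric of dimension $D\ge6$ satisfying \eqref{range}. Then \eqref{WAVE} has no non-trivial outgoing solution $e^{-i\omega t}u$ with $\Im\omega\ge0$.
\end{theorem}

Let $T$ be the stationary Killing field. Let $\EE[\phi](\tau)$ be the non-degenerate energy on a foliation $\Sigma_\tau$ which crosses the horizon and ends at spacelike or null infinity. Precise definitions, including that of ``outgoing'', are in Section~\ref{notation}.

\begin{theorem}\label{T2}
For such $g$ there are a constant $C$ and a compact interval $I_0\subset(r_+,\infty)$ such that all finite energy solutions of \eqref{WAVE} satisfy
\begin{equation}\label{EB}\tag{EB-MP}
\EE[\phi](\tau)\le C\,\EE[\phi](0),\qquad \tau\ge0,
\end{equation}
\begin{equation}\label{I1}\tag{ILED1-MP}
\int_{\tau\ge0}\Big(1_{I_0}|\pa_r\phi|^2+(1-1_{I_0})\frac{|\pa\phi|^2}{r^{3/2}}+\frac{|\phi|^2}{r^{7/2}}\Big)\le C\,\EE[\phi](0),
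\end{equation}
\begin{equation}\label{I2}\tag{ILED2-MP}
\int_{\tau\ge0}\frac{|\pa\phi|^2}{r^{3/2}}\le C\,\EE[\phi](0)+C\,\EE[T\phi](0).
\end{equation}
\end{theorem}

The method of~\cite{DR} then gives $\tau^{-2}$ decay of the energy flux, and pointwise decay.

The proof rests on two observations. First, evaluating the angular equation at a point where the eigenfunction has maximal modulus gives an exact formula for the radial potential. In it, all separation constants are replaced by coefficients of known sign (Section~\ref{potential}). Second, at superradiant frequencies the potential has a convexity property which makes one explicit current monotone from the horizon to infinity (Section~\ref{super}). High frequencies are treated in Section~\ref{high}, and the two theorems are completed in Sections~\ref{upper} and~\ref{phys}. Decay rates follow in Section~\ref{pwise}. Section~\ref{disc} compares the argument with earlier ones, and Section~\ref{mass} extends Theorem~\ref{T1} to fields of arbitrary mass.

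\section{Notation}\label{notation}
Put $d=D-1\ge5$ and $x=r^2$. For $n\in S^{d-1}$ write $(n_{2i-1},n_{2i})=\mu_i(\cos\varphi_i,\sin\varphi_i)$ and $\Phi_i=\pa_{\varphi_i}$. We may take $a_i\ge0$. For a coordinate index $1\le\alpha\le d$, let $a_\alpha$ be the spin of the plane containing $n_\alpha$, with $a_d=0$ if $d$ is odd. Set
\[
\theta_\alpha=\frac{x}{x+a_\alpha^2},\qquad E=\sum_\alpha\theta_\alpha n_\alpha^2,\qquad
\Pi=\frac1{2Mx}\prod_\alpha(x+a_\alpha^2)^{1/2},\qquad \delta=\Pi-1,
\]
and define $\theta_i$ likewise. The metric is
\[
g=-dt^2+\frac{\Pi E}{\delta}dr^2+\sum_\alpha(x+a_\alpha^2)dn_\alpha^2+\frac1{\Pi E}\Big(dt-\sum_i a_i\mu_i^2d\varphi_i\Big)^2,
\]
and $x_+=r_+^2$ is the largest zero of $\delta$. \emph{Throughout, a prime denotes $x\,d/dx$.} We also use the coordinate $s$ with $ds=dx/(x\delta)$. The volume form is $M\Pi\delta xE\,dt\,ds\,dn$, and
\begin{equation}\label{box}
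\tfrac14\Pi\delta xE\,\Box_g=\pa_s^2-\tfrac14\Pi xZ^2+\tfrac14\Pi\delta\Big(\sum_{\alpha<\beta}\theta_\alpha\theta_\beta L_{\alpha\beta}^2-xE\,T^2\Big).
\end{equation}
Here $T=\pa_t$, $L_{\alpha\beta}=n_\alpha\pa_\beta-n_\beta\pa_\alpha$ and $Z=T+\sum a_i\Phi_i/(x+a_i^2)$. The field $Z$ is timelike, since $g(Z,Z)=-\delta E/\Pi$. Freezing its coefficients at $x_+$ gives the Killing generator $K$ of the future horizon $\mathcal H^+$.

Define
\[
\nu=\Pi'/\Pi=\tfrac12\sum\theta_\alpha-1,\qquad \sigma=\nu/\delta,\qquad \eta=\delta'/\delta=\nu+\sigma .
\]
We shall often rescale so that a given point $x_0\ge x_+$ becomes $1$, and then write $\vt=1/(x+1)$. For $x\ge1$, assumption \eqref{range} gives $\theta_\alpha\ge1-\vt\ge\frac12$. Since $\theta_\alpha'=\theta_\alpha(1-\theta_\alpha)$, we have $\nu'\ge0$ and
\begin{equation}\label{nu}
\begin{aligned}
&\nu\ge\tfrac32-2\vt,&&\nu'\le\vt(\nu+\tfrac12)&&(d\text{ odd}),\\
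&\nu\ge2-3\vt,&&\nu'\le\vt(\nu+1)&&(d\text{ even}).
\end{aligned}
\end{equation}
In both cases $\nu\ge\frac32-2\vt\ge\frac12$, so the horizon is non-degenerate. Moreover $\nu'\ge\frac14\sum(1-\theta_\alpha)\ge\frac14(3-2\nu)$. Thus $x^2\Pi_{xx}/\Pi=\nu^2-\nu+\nu'>0$, and $\Pi$ is strictly convex in $x$.

In the coordinates $X_\alpha=(x+a_\alpha^2)^{1/2}n_\alpha$, with $\rho=|X|$, the metric differs from the Minkowski metric by a symbol of size $O(\rho^{-3})$. Let $\Sigma_0$ be a $\Phi_i$-invariant spacelike hypersurface which crosses $\mathcal H^+$ and on which either $t$ or $t-\sqrt{1+\rho^2}$ is constant for large $\rho$. Let $\Sigma_\tau$ be its translates by $T$. Let $N$ be an invariant future timelike field, equal to $T$ for large $r$. With $J^N$ and $K^N$ the usual currents~\cite{DR}, put
\[
\EE[\phi](\tau)=\int_{\Sigma_\tau}J^N_\mu[\phi]n^\mu_{\Sigma_\tau}.
\]
Finite energy data are the limits in this norm of smooth data vanishing for large $r$. The norm $|\pa\phi|$ is taken in a frame regular at $\mathcal H^+$.

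We use two standard estimates.

\medskip\noindent
{\bf (A) The red-shift.} By~\cite[Theorem 7.1]{lect}, whose proof is independent of the dimension, we can arrange that $K^N[\phi]\gtrsim|\pa\phi|^2$ and $Nr<0$ in a thin collar $r_+\le r\le r_1$. We take it so thin that $K$ is timelike for $r_+<r\le r_1$. Impose the Dirichlet condition at $r_1$. As $Nr<0$, the boundary term there has a favourable sign. So solutions of $\Box_g\phi=F$ in the collar satisfy
\[
\sup_{\tau\ge0}\EE[\phi](\tau)+\int_{\tau\ge0}(|\pa\phi|^2+|\phi|^2)\lesssim\EE[\phi](0)+\int_{\tau\ge0}|F|^2 .
\]
In particular, they decay exponentially if $F=0$.

\medskip\noindent
{\bf (B) The Morawetz estimate.} Let $\tilde g$ be the metric on $\mathbb R^{1+d}$ obtained by cutting off $g$ to the Minkowski metric inside a sufficiently large ball. The estimate of~\cite{Mor}, which is stable under such small perturbations~\cite{MS}, gives for $\Box_{\tilde g}\phi=F$
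\[
\sup_{\tau\ge0}\EE[\phi](\tau)+\int_{\tau\ge0}\Big(\frac{|\pa\phi|^2}{\langle\rho\rangle^{3/2}}+\frac{|\phi|^2}{\langle\rho\rangle^{7/2}}\Big)\lesssim\EE[\phi](0)+\int_{\tau\ge0}\langle\rho\rangle^{3/2}|F|^2 .
\]
For either type of foliation, Hardy's inequality bounds the boundary terms of the multiplier by $\EE$.

\medskip
Finally, write $L^2_\ell=\langle\rho\rangle^{-\ell}L^2(\mathbb R^d)$, and similarly $H^2_\ell$. The free resolvent
\[
\mathcal R_0(\omega)=(-\Delta-\omega^2)^{-1}:L^2_{5/4}\to H^2_{-5/4}
\]
is norm continuous on $\Im\omega\ge0$~\cite{Agm,Jen}. We call $e^{-i\omega t}u$ \emph{outgoing} if it has finite energy near $\mathcal H^+$ and $u$ agrees for large $\rho$ with $\mathcal R_0(\omega)h$ for some $h\in L^2_{5/4}$. For real $\omega\ne0$ this implies the Sommerfeld condition.

\section{The radial potential}\label{potential}
Fix integers $m=(m_i)$ and consider functions with $\Phi_iu=im_iu$. On $e^{-i\omega t}u$, the operator \eqref{box} acts as
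\[
\PP(\omega)=\pa_s^2+\tfrac14\Pi\big(xw^2-\delta\,\mathcal V(x)\big),
\]
where
\[
w=\omega-\Omega,\qquad\Omega=\sum_i\frac{a_im_i}{x+a_i^2},\qquad
\mathcal V(x)=-\sum_{\alpha<\beta}\theta_\alpha\theta_\beta L_{\alpha\beta}^2-\omega^2xE .
\]
Until Section~\ref{upper}, $\omega$ is real.

The self-adjoint elliptic operators $\mathcal V(x)$ on the sphere commute with each other; this is the separability of~\cite{FKK}. Indeed, if the $a_\alpha^2$ are replaced by distinct numbers, then
\[
x^{-2}\mathcal V(x)=-\sum_\alpha\frac{H_\alpha}{x+a_\alpha^2},\qquad H_\alpha=\omega^2n_\alpha^2+\sum_{\beta\ne\alpha}\frac{L_{\alpha\beta}^2}{a_\beta^2-a_\alpha^2}.
\]
The $H_\alpha$ commute, because $L_{\alpha\beta}$ commutes with $n_\alpha^2+n_\beta^2$ and with $L_{\alpha\gamma}^2+L_{\beta\gamma}^2$. The general case follows by continuity. So there is an orthonormal basis of functions $Y$, independent of $x$, with $\Phi_iY=im_iY$ and $\mathcal V(x)Y=V(x)Y$.

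\begin{lemma}\label{structure}
Let $n$ be a maximum point of $|Y|$, and evaluate $E$ and $\mu_i$ at $n$. Then
\begin{equation}\label{Lambda}
V=xE(\Lambda-\omega^2),\qquad
\Lambda=\sum_i\frac{\beta_i^2}{x+a_i^2}+\sum_{j=1}^{d-1}\frac{\gamma_j^2}{x+c_j},\qquad m_i=\beta_i\mu_i,
\end{equation}
with real constants $\beta_i,\gamma_j$ and $0\le c_j\le x_+$.
\end{lemma}
\begin{proof}
Near $n$ write $Y=e^{f_1+if_2}$. The form $H=-\operatorname{Hess}f_1+df_2\otimes df_2$ is non-negative on the tangent space $n^\perp$. The real part of $\mathcal VY/Y$ at $n$ is
\[
V=\sum_{\alpha<\beta}\theta_\alpha\theta_\beta H(L_{\alpha\beta},L_{\alpha\beta})-\omega^2xE .
\]
Let $\mathbf A$ be the compression of $\operatorname{diag}(a_\alpha^2)$ to $n^\perp$. Its eigenvalues $c_j$ lie in $[0,x_+]$. Lagrange's identity and the Schur complement formula give, for $\xi\perp n$,
\[
\sum_{\alpha<\beta}\theta_\alpha\theta_\beta(n_\alpha\xi_\beta-n_\beta\xi_\alpha)^2=xE\,\langle\xi,(x+\mathbf A)^{-1}\xi\rangle .
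\]
Thus the formula for $V$ holds with $\Lambda=\operatorname{tr}H(x+\mathbf A)^{-1}$. If $\mu_i\ne0$, then $\Phi_i/\mu_i$ is a unit eigenvector of $\mathbf A$ with eigenvalue $a_i^2$, and $H(\Phi_i,\Phi_i)\ge(\Phi_if_2)^2=m_i^2$. If $\mu_i=0$, then $m_i=0$ and we take $\beta_i=0$. Computing the trace in an eigenbasis containing these vectors gives \eqref{Lambda}.
\end{proof}

In the separated equation, $E$ always denotes this function of $x$ alone. If $u$ is outgoing and $\PP(\omega)u$ has compact support, then $R=\langle u,Y\rangle$ satisfies
\begin{equation}\label{ODE}
R_{ss}+qR=f,\qquad q=\tfrac14\Pi\delta xE\,B,\qquad B=\omega^2-\Lambda+b,\qquad b=\frac{w^2}{\delta E}.
\end{equation}
Near the horizon, $R$ is $e^{-ik_+s}$ times an analytic function of $x$, where $k_+=r_+w(x_+)/2$. Near infinity, $R=r^{-(d-1)/2}e^{i\omega r}(c+O(1/r))$ if $\omega\ne0$, and $R=O(r^{2-d})$ if $\omega=0$. These expansions can be differentiated. The flux
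\[
J=\Im(\bar RR_s),\qquad J_s=\Im(f\bar R),
\]
has the sign of $-k_+$ near the horizon and that of $\omega$ near infinity, unless $R$ vanishes identically there.

We call any choice of $(\omega,n,\beta,\gamma,c)$ as in \eqref{Lambda} a \emph{frequency}, whether or not it comes from an eigenfunction. Its size is $\lambda=(\omega^2+|\beta|^2+|\gamma|^2)^{1/2}$. For eigenfunctions, $\lambda^2\sim\omega^2+\|\nabla Y\|^2$, as one sees by evaluating $V$ at $x_+$.

Put $S=-\Lambda'$ and $e=E'/E$. Termwise differentiation gives, for $x\ge1$,
\begin{equation}\label{S}
(1-\vt)\Lambda\le S\le\Lambda,\qquad \Lambda''\ge(1-2\vt)S,\qquad 0\le e\le\vt,\qquad -\vt\le e'\le0 .
\end{equation}
For the last two, note that $e=\langle1-\theta\rangle$ and $e'=\langle(1-\theta)(1-2\theta)\rangle-e^2$, with averages taken with weights $\theta_\alpha n_\alpha^2/E$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
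\Big(\sum|m_i|\theta_i\Big)^2\le xE\Lambda,\qquad \Omega^2\le(1-E)\Lambda .
\end{equation}
In particular, if $\lambda\ne0$ then $B<0$ at every zero of $w$.

The next lemma rules out stable trapping.

\begin{lemma}\label{trap}
Let $\lambda\ne0$. At any $x>x_+$ with $B=B'=0$ we have $B''>0$. The set $\{B\le0\}$ is empty, a point or an interval. In the last case, $B<0$ in its interior, and its endpoints in $(x_+,\infty)$ are simple zeros.
\end{lemma}
\begin{proof}
Take $x_+=1$ and write $B=\Pi b-\mathcal A$, where $\mathcal A=\Lambda-\omega^2+w^2/E$. Put $\mathbf a=(a_i\mu_i)$ and $v=\beta-\omega\mathbf a$. The formula for inverting a rank one perturbation gives
\[
\mathcal A=\big\langle v,(x+\operatorname{diag}(a_i^2)-\mathbf a\otimes\mathbf a)^{-1}v\big\rangle+\sum_j\frac{\gamma_j^2}{x+c_j}.
\]
This is a non-negative combination of functions $(x+c)^{-1}$ with $0\le c\le1$.

At a double zero we have $w\ne0$, so $\mathcal A=\Pi b>0$ and $\varpi=-\mathcal A'/\mathcal A\in[1-\vt,1]$. With $z=w'/w$, the condition $B'=0$ gives
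\[
S/b=-b'/b=\nu+\varpi,\qquad 2z=\sigma+e-\varpi .
\]
Now
\[
S-\Lambda''\ge2\sum\frac{\beta_i^2\theta_i(1-\theta_i)}{x+a_i^2},\qquad
w''=\sum\frac{\beta_i\mu_ia_i\theta_i(1-2\theta_i)}{x+a_i^2}.
\]
By Cauchy--Schwarz, $(S-\Lambda'')/b\ge2\delta(w''/w)^2\ge-2w''/w-1/(2\delta)$. Using also $e'\le0$ and $\eta'=\nu'\Pi/\delta-\sigma\eta$, we get
\[
\frac{B''}b\ge(\nu+\varpi)^2-(\nu+\varpi)-2z^2+\sigma\eta-\frac{\nu'\Pi}{\delta}-\frac1{2\delta}.
\]
Put $y=1-2\vt\in(0,1)$, so that $y\le\varpi-e\le\varpi$. Then
\[
\sigma^2-2z^2\ge\tfrac12\sigma^2+\sigma y-\tfrac12\varpi^2,\qquad
(\nu+\varpi)^2-(\nu+\varpi)-\tfrac12\varpi^2\ge\nu^2+\nu y-\tfrac12 ,
\]
the second because its left side increases with $\varpi$. Hence
\[
\frac{B''}{b}>\eta\Big(\frac\eta2+y-\frac{\nu'+1/2}{\nu}\Big).
\]
Convexity of $\Pi$ gives $\eta\ge x/(x-1)=(1+y)/(2y)$. By \eqref{nu}, the bracket is then at least
\[
\frac{1-5y+6y^2+12y^3}{4y(1+2y)}\quad(d\text{ odd}),\qquad
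\frac{1-6y+7y^2+18y^3}{4y(1+3y)}\quad(d\text{ even}).
\]
Both are positive for $y\le\frac16$. For $y\ge\frac16$ the numerators are at least $1-5y+8y^2>0$ and $1-6y+10y^2>0$. This proves the first claim.

The argument applies equally after adding $\kappa/x$ to $\Lambda$, for any $\kappa\ge0$. So $xB$ has no local maximum with non-negative value, and the remaining claims follow.
\end{proof}

\section{The superradiant case}\label{super}
Let $R$ solve \eqref{ODE} with $f=0$. Define
\[
Q=\begin{cases}\Re(\bar RR_s)+\dfrac{2q}{q_s}\,|R_s-i\sqrt q\,R|^2&\text{where }q>0,\ q_s\ne0,\\[6pt]
\Re(\bar RR_s)&\text{where }q\le0.\end{cases}
\]
This is continuous across simple zeros of $q$. Differentiating, we find in the two cases
\begin{equation}\label{mono}\tag{MC}
Q_s=\Big(3-\frac{2qq_{ss}}{q_s^2}\Big)|R_s-i\sqrt q\,R|^2,\qquad\quad Q_s=|R_s|^2-q|R|^2 .
\end{equation}
So $Q$ is a monotone current provided that, wherever $q>0$,
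\begin{equation}\label{conv}
q_s\ne0,\qquad 2qq_{ss}\le3q_s^2 .
\end{equation}
The inequality says that $q^{-1/2}$ is convex in $s$. We verify \eqref{conv} on both sides of a zero of $w$. The $m_i$ may have different signs, so $w$ need not be monotone.

\begin{lemma}\label{inner}
Let $\omega>0>w(x_+)$, and let $x_*$ be the first zero of $w$. Then $q'<0$ on $[x_+,x_*]$, and $q_{ss}<0$ at the points of $(x_+,x_*]$ where $q>0$.
\end{lemma}
\begin{proof}
Put $A=x\Lambda$, $G=\sqrt{EA}$, $o=\omega\sqrt x$ and
\[
y=\sqrt x\,\Omega=\sum m_i\sqrt{\theta_i(1-\theta_i)},\qquad k=y-o\ge0 .
\]
Then $4q=\Pi(k^2-\delta V)$ and $V=E(A-o^2)$. By \eqref{CS} and $\theta_i\ge\frac12$,
\begin{equation}\label{y}
|y|\le G,\qquad |y'|\le G/6,\qquad|y''|\le G/4,\qquad|\nu y+2y'|\le\nu G .
\end{equation}
Indeed, in the last three expressions the $i$th term of $y$ is multiplied by $\frac12-\theta_i$, by $\frac14-2\theta_i(1-\theta_i)$ and by $\nu+1-2\theta_i$. The bound for $y'$ amounts to $3a(1-a^2)\le1+a^2$ for $a=a_i/r$, which follows from $4a^3\ge3a-1$.

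We have $o^2\le y^2\le(1-E)A$. Hence
\[
V\ge EG^2,\qquad V\ge G^2-o^2,\qquad 0\le k\le G-o .
\]
Cauchy--Schwarz also gives $y^2\le\sum\beta_i^2\theta_i(1-\theta_i)\le A'$. Together with $A''\ge-A'$ and $E''\ge-E'$, this yields
\[
V'\ge0,\qquad V''\ge-V'-2Eo^2 .
\]
Consider
\[
H=-4q'/\Pi=\nu(1+2\delta)V+\delta V'-k(\nu k+2k').
\]
By \eqref{y}, $\nu k+2k'\le\nu(G-o)$. Therefore
\[
H\ge2\nu\delta V+2\nu o(G-o)>0,
\]
which is the first claim.

Since $4q_s=-\Pi\delta H$, the second claim follows from $H'+\nu H/\delta>0$. In $H'$, the coefficient of $\nu'$ is $(1+2\delta)V-k^2\ge0$. After inserting the bound for $V''$, the coefficient of $V'$ is $\nu(2+3\delta)-\delta\ge0$. Thus
\[
H'\ge2\nu^2V-2\delta Eo^2-2k'^2-2k(\nu k'+k'').
\]
By homogeneity, assume that $G=1$ at the point considered. If $q>0$ there, then $\delta<(1-o)^2/V$. So $\delta E\le(1-o)^2$ and $(1-o)/\delta\ge1+o$. Using \eqref{y}, we obtain
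\begin{align*}
H'+\frac{\nu H}\delta\ge{}&\big[2\nu^2o(1-o)-2o^2(1-o)^2\big]\\
&+\Big[4\nu^2-2\Big(\frac16+\frac o2\Big)^2-(1-o)\Big(\frac\nu3+\frac12\Big)\Big].
\end{align*}
As $\nu\ge\frac12$, the first bracket is non-negative. The second is concave in $o$ and positive at $o=0$ and $o=1$.
\end{proof}

On the outer side we work with $B$. In terms of $L=q'/q=\nu+\eta+1+e+B'/B$, the inequality in \eqref{conv} reads $2L'\le(L-\eta)^2-\eta^2$. Recall that $e\ge0\ge e'$. So at points with $B>0$ and $B'>0$, condition \eqref{conv} follows from
\begin{equation}\label{convB}
B''+\Gamma B\le(\nu+1)B'+\frac{3B'^2}{2B},\qquad
\Gamma=2\nu'+\frac{\sigma\nu'}\nu-\frac{\sigma^2}2-\nu-\frac12 .
\end{equation}

\begin{lemma}\label{outer}
Let $\lambda\ne0$ and $w(x_*)=0$, where $x_*\ge x_+$. Then $B<0$ on $[x_*,2x_*]$. On $[2x_*,\infty)$ we have $B'>0$, and \eqref{conv} holds there wherever $q>0$.
\end{lemma}
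\begin{proof}
Take $x_*=1$, and put $\xi=x-1$ and $h_i=a_i/(1+a_i^2)\le\frac12$. Then
\[
\omega=\sum\beta_i\mu_ih_i,\qquad w=\frac\xi x\sum\beta_i\mu_ih_i\theta_i .
\]
Cauchy--Schwarz gives
\begin{equation}\label{om}
\omega^2\le\frac{x+1}4\Lambda,\qquad b\le\frac{\xi^2}{4x\delta}\Lambda .
\end{equation}
For $\xi>0$, convexity of $\Pi$ gives $\delta>\xi/2$. Thus $B<0$ on $[1,2]$. From now on $x\ge2$, so $\vt\le\frac13$.

\emph{Step 1: the bound $\delta\ge\frac58\nu\xi$.} We have
\[
\Pi(x)\ge\frac{\Pi(x)}{\Pi(1)}=\frac1x\prod_\alpha\Big(1-\frac{\xi\theta_\alpha}x\Big)^{-1/2}=:\tilde\Pi .
\]
Regard $\tilde\Pi-1-\frac58\nu\xi$ as a function of $\theta\in[0,1]^d$. It is non-decreasing in each variable as long as $\tilde\Pi\ge5x/8$. For odd $d$, compare with the point having four entries $1-\vt$, one entry $1$ and the rest $0$. For even $d$, compare with six entries $1-\vt$ and the rest $0$. At these points $\tilde\Pi$ equals $(x+1)^2/(4r)$ and $(x+1)^3/(8x)$, both of which exceed $5x/8$. The required inequality becomes, respectively,
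\[
(r-2)^2(4r^3+5r^2+5r+5)+17r-24\ge0,\qquad (x-1)(x-2)^2+3\ge0 .
\]
Both hold, as $r\ge\sqrt2>24/17$.

\emph{Step 2: derivatives of $b$.} Write $b=Pv^2$, where
\[
P=\frac{\xi^2}{x^2\delta},\qquad v=\sum v_i,\qquad v_i=\frac{\beta_i\mu_ih_i\theta_i}{\sqrt E}.
\]
By \eqref{S}, both $|v_i'|$ and $|v_i''|$ are at most $\vt|v_i|$. Moreover $(\sum|v_i|)^2\le(x+1)S/4$. With $\varsigma=\sigma\xi\le\frac85$, it follows that
\[
P\Big(\sum|v_i|\Big)^2\le\epsilon S,\qquad\epsilon=\frac{\varsigma(1-x^{-2})}{4\nu}.
\]
We have $\nu\ge\frac32-2\vt\ge1-x^{-2}$, the last inequality being $x(x-1)(x-2)+2\ge0$. So $\epsilon\le\varsigma/4\le\frac25$ and $\epsilon\nu\le\frac25$.

The function $z=P'/P=(2-\varsigma)/\xi-\nu$ lies in $[-\nu,2-\varsigma]$, whence $\epsilon|z|\le\frac25$. Also
\[
\frac{P''}P=z^2+z'\le\nu^2+\frac{\nu(3\varsigma-4)}\xi+\frac{(2-\varsigma)^2+\varsigma^2-2x}{\xi^2}\le\nu^2+\frac{12}5\nu\vt .
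\]
We conclude that $b\le\frac25S$ and
\[
|b'|\le(\tfrac25+2\epsilon\vt)S,\qquad
b''\le\tfrac25\big(\nu+\tfrac{12}5\vt+4\vt+2\vt^2+2\vt\big)S\le(0.4\nu+3.7\vt)S .
\]
Consequently $B'\ge S/3>0$ and $(\nu+1)B'\ge(0.6\nu+0.6-1.6\vt)S$. With \eqref{S} and \eqref{nu}, this gives
\begin{equation}\label{a1}
(\nu+1)B'-B''\ge(0.2\nu+1.6-7.3\vt)S\ge(1.9-7.7\vt)S .
\end{equation}

\emph{Step 3: proof of \eqref{convB}.} By \eqref{om}, $B\le\frac25S+\frac14(x-3)\Lambda$. Use $\Lambda\ge S$ for $x\le3$ and $\Lambda\le\frac43S$ for $x\ge3$. In both cases $B\le(2x-3)S/6$. So where $B>0$,
\begin{equation}\label{a2}
\frac{3B'^2}{2B}\ge\frac S{2x-3}.
\end{equation}
By \eqref{nu}, $\nu'\le\vt\min(2\nu,\nu+1)$, and $\nu<1$ forces $\vt>\frac14$. Hence $2\nu'-\nu\le4\vt-1$ and $\Gamma\le4\vt+2\vt^2-\frac32$. This is at most $\frac1{18}$, and it is negative for $x\ge\frac52$. Therefore $\Gamma B\le S/54<0.02\,S$.

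In view of \eqref{a1} and \eqref{a2}, it remains to check that
\[
1.88-\frac{7.7}{x+1}+\frac1{2x-3}=\frac{3.76x^2-16.28x+18.46}{(x+1)(2x-3)}>0 .
\]
The numerator has negative discriminant, so this holds.
\end{proof}

\begin{proposition}\label{real}
For real $\omega$, every outgoing solution of \eqref{ODE} with $f=0$ vanishes.
\end{proposition}
\begin{proof}
The flux $J$ is constant. Comparing its signs at the two ends, we find $R=0$ unless $\omega=k_+=0$ or $\omega k_+<0$.

If $\omega=k_+=0$, then $q\le0$: this is trivial if $\lambda=0$, and otherwise follows from Lemma~\ref{outer}, since $B\to0$ at infinity. So $\Re(\bar RR_s)$ is non-decreasing and tends to zero at both ends. Thus $R$ is constant, hence zero.

If $\omega k_+<0$, we may assume $\omega>0$ after complex conjugation. By Lemmas~\ref{inner} and~\ref{outer}, $q$ has two simple zeros and $Q$ is non-decreasing on the whole exterior. At the horizon, $R_s-i\sqrt qR=O(\delta)$ and $|q_s|\sim\delta$, so $Q=O(\delta)$. At infinity, $R_s-i\sqrt qR=O(\delta|R|)$ and $q_s/q\sim\delta$, so $Q=O(\delta|R|^2)=O(1/r)$. Thus $Q$ vanishes identically. By \eqref{mono}, $R=0$ where $q<0$, and hence everywhere.
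\end{proof}

\section{The high frequency case}\label{high}
\begin{proposition}\label{HF}
There is a compact interval $I_0$ of exterior radii with the following property. For every compact interval $I\supset I_0$ of exterior radii there are $\lambda_0,C,C_1$ such that, if $\lambda\ge\lambda_0$ and $f$ is supported in $I$, outgoing solutions of \eqref{ODE} satisfy
\begin{equation}\label{HFest}
\int_I\big(|R_s|^2+|R|^2+\lambda^2\chi|R|^2\big)ds\le C\int|f|^2ds+C_1\,\omega\Im\int f\bar R\,ds .
\end{equation}
For each frequency, either $\chi=1$, or else $|\omega|\ge\lambda/C$ and $\chi=(s-s_0)^2$. The point $s_0$ depends on the frequency and stays in a compact subset of the interior of $I_0$.
\end{proposition}
\begin{proof}
The frequencies with $\lambda=1$ form a compact set. It suffices to fix one of them, the reference frequency, and treat large multiples of frequencies close to it. Put $\mathcal E=|R_s|^2+q|R|^2$. We first choose points $x_L,x_R$ on either side of $I$, according to the properties of the reference frequency.

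\emph{If $k_+\ne0$}, take $x_L$ so that $q\sim\lambda^2$ on $[x_+,x_L]$. Gronwall's inequality for $\mathcal E_s=q_s|R|^2$ gives $\mathcal E\lesssim\lambda|J|$ at $x_L$.

\emph{If $\omega\ne0$}, take $x_R$ so large that $B\sim\lambda^2$ on $[x_R,\infty)$. There $u=(r\delta)^{1/2}R$ solves $u_{rr}+(\omega^2+W)u=0$, with $W=O(\lambda^2r^{-2})$ and $W_r=O(\lambda^2r^{-3})$. The same argument gives $\mathcal E\lesssim\lambda|J|$ at $x_R$.

\emph{If $k_+=0$}, then $q(x_+)=0$ and $q'(x_+)<0$. Take $x_L$ so that, for nearby frequencies, $q(x_L)<0$ and $q_s,q_{ss}<0$ on $(x_+,x_L]$. Applying \eqref{mono} to $R$ or $\bar R$ gives $\Re(\bar RR_s)\ge0$ at $x_L$.

\emph{If $\omega=0$}, then nearby frequencies have $\Lambda\sim\lambda^2/x$ and $b,b',b''=O(\lambda^2x^{-3/2})$. Take $x_R$ so that, for nearby frequencies, $B(x_R)<0$ and $B'>0$, $B''<0$, $\Gamma<0$ on $[x_R,\infty)$. Then \eqref{convB} and \eqref{mono} give $\Re(\bar RR_s)\le0$ at $x_R$.

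In every case, nearby frequencies have no double zero outside $[x_L,x_R]$. By compactness, all double zeros lie in one compact set. Choose $I_0$ to contain this set in its interior.

On $[x_L,x_R]$ we use the identity
\begin{align*}
\big(y\mathcal E+h\Re(\bar RR_s)\big)_s={}&(y_s+h)|R_s|^2+\big((yq)_s-hq\big)|R|^2\\
&+h_s\Re(\bar RR_s)+\Re\big(f(2y\bar R_s+h\bar R)\big).
\end{align*}
Let $\kappa$ be a large constant. Lemma~\ref{trap} leaves three cases for the reference frequency.

(a) \emph{$q$ is positive.} Then $\omega\ne0$ and $w$ has no zero, so $\omega k_+>0$. The boundary terms are therefore bounded by a multiple of
\[
\lambda|J(x_L)|+\lambda|J(x_R)|\lesssim\omega\Im\int f\bar R\,ds .
\]
The choice $y=e^{\kappa s}$, $h=0$ gives \eqref{HFest} with $\chi=1$.

(b) \emph{$q$ has a non-degenerate double zero and is positive elsewhere.} The boundary terms are bounded as in (a). For a nearby frequency, let $s_0$ be the nearby critical point of $q$. Take $y=\sinh\kappa(s-s_0)$ and $h=\zeta y_s$, where the cutoff $\zeta$ equals $1$ near $s_0$ and is supported where $q_{ss}\gtrsim\lambda^2$. The first two terms on the right of the identity control $|R_s|^2+\lambda^2(s-s_0)^2|R|^2$. Integrating $((s-s_0)\zeta|R|^2)_s$ shows that they also control $\lambda\int|R|^2$. This absorbs the term containing $h_s$.

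(c) \emph{$q$ is negative on an interval.} Take $h=0$. Take $y=e^{\kappa s}$ near and to the right of the right turning point, and $y=-e^{-\kappa s}$ near and to the left of the left one. If $q<0$ at $x_L$ or $x_R$, take $y=0$ near that endpoint instead. The bulk then controls $|R_s|^2+\lambda^2|R|^2$, except on a set where $q\le-c\lambda^2$.

Let $\zeta$ be a cutoff on $[x_L,x_R]$ which equals $1$ on that set and is supported where $q\le-c\lambda^2/2$. Multiply \eqref{ODE} by $\zeta^2\bar R$. Any boundary terms have the good sign, so
\[
\int\zeta^2(|R_s|^2+\lambda^2|R|^2)\lesssim\int(|R|^2+|fR|).
\]
The left side bounds $\lambda|J|$ at some point. Hence $\lambda|J|\lesssim\int(|R|^2+\lambda|fR|)$ at both endpoints. For large $\lambda$ we conclude that $\int(|R_s|^2+\lambda^2|R|^2)\lesssim\int|f|^2$.

The last term of \eqref{HFest} is non-negative in (a) and (b), and is $O(\int|f|^2)$ in (c). So one constant $C_1$ serves in all cases.
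\end{proof}

\section{The upper half-plane}\label{upper}
In this section $m$ is fixed, so that $\PP(\omega)$ is elliptic for $r>r_+$. We do not separate the remaining variables.

For $\omega$ in a bounded subset of $\Im\omega\ge0$, an outgoing solution with compactly supported source is controlled at both ends by its $H^1$ norm on a compact set. Near the horizon, apply (A) and Duhamel's formula to a cutoff of $u$. Near infinity, write a cutoff of $u$ as $\mathcal R_0(\omega)h$. Far enough out, the $O(\rho^{-3})$ perturbation has small norm from $H^2_{-5/4}$ to $L^2_{5/4}$, so $h$ is bounded by the commutator with the cutoff. Elliptic regularity and Rellich's theorem now give the following.

\medskip\noindent
{\bf (C) Compactness.} Let $u_j$ be outgoing, with convergent frequencies $\omega_j$ and convergent metric parameters. Suppose that the sources have a fixed compact support and converge in $L^2$, and that the $u_j$ are bounded in $L^2$ on a sufficiently large compact set. Then a subsequence converges in $L^2_{\rm loc}$ to an outgoing solution of the limiting problem.

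\medskip
For $\Im\omega>0$, consider the form $\mathfrak q(u,v)=-\langle\PP(\omega)u,v\rangle$ on the space $\mathcal X$ with norm
\[
\|u\|_{\mathcal X}^2=\int\big(|u_s|^2+\Pi\delta|\nabla_nu|^2+\Pi^2x|u|^2\big)ds\,dn .
\]
Solutions in $\mathcal X$ with compactly supported source are exactly the outgoing ones. At infinity this is clear, since $\mathcal X$ is $H^1$ there. At the horizon, finite energy implies membership in $\mathcal X$, because $e^{-ik_+s}$ decays. Conversely, the Dirichlet problem in the collar has at most one solution in $\mathcal X$, since the $K$-energy is positive and conserved. So a cutoff of $u$ coincides with the finite energy solution furnished by (A).

Multiplication by $w$ is invertible on $\mathcal X$, and $-\Im\mathfrak q(u,wu)$ equals
\[
\Im\omega\int\Big(|u_s|^2+\tfrac14\Pi\delta\sum\theta_\alpha\theta_\beta|L_{\alpha\beta}u|^2+\tfrac14\Pi x(|w|^2+\delta E|\omega|^2)|u|^2\Big)ds\,dn
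\]
up to terms with coefficients $w_s$ and $\Pi\delta xE\Omega$. Those terms are compact, as they decay at both ends relative to the norm. Hence $\PP(\omega):\mathcal X\to\mathcal X^*$ is a holomorphic Fredholm family of index zero.

Moreover, for fixed $u\ne0$,
\begin{equation}\label{pencil}
-\mathfrak q(u,u)=A_0\omega^2-2A_1\omega+A_2,
\end{equation}
with real coefficients, $A_0=\frac14\int\Pi x(1+\delta E)|u|^2$ and $A_2\le A_0\sup\Omega^2$. Non-real roots of this polynomial thus satisfy $|\omega|\le\sup|\Omega|$.

\begin{proof}[Proof of Theorem~\ref{T1}]
We may fix $m$. Real $\omega$ are excluded by Proposition~\ref{real}. Keep $r_+$ fixed and replace $a$ by $\kappa a$, $0\le\kappa\le1$. This preserves \eqref{range}. It changes the norm of $\mathcal X$ to an equivalent one, and $\mathfrak q$ depends continuously on $\kappa$.

Consider the set of $\kappa$ for which there is a mode with $\Im\omega>0$. It does not contain $0$, by \eqref{pencil}. It is open, by Rouch\'e's theorem for Fredholm families~\cite{GS}. It is also closed: the frequencies stay bounded by \eqref{pencil}, normalised modes converge to a non-trivial outgoing mode by (C), and the limiting frequency cannot be real. So the set is empty.
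\end{proof}

Arguing by contradiction with (C) and Theorem~\ref{T1}, we obtain
\begin{equation}\label{low}
\|\PP(\omega)^{-1}f\|_{H^1(I)}\lesssim\|f\|_{L^2},\qquad\operatorname{supp}f\subset I,
\end{equation}
uniformly on bounded subsets of $\Im\omega>0$. By (C) and uniqueness, $\PP(\omega)^{-1}f$ extends continuously to the real axis, where it is outgoing and still satisfies \eqref{low}.

We can now justify the Fourier transform in time. Let $F$ be smooth, of azimuthal number $m$, and compactly supported in $\{t>0,\ r\in I\}$. Let $\phi$ be the forward solution of $\Box_g\phi=F$. It grows at most exponentially. So for large $\Im\omega$,
\[
\hat\phi(\omega)=\int e^{i\omega t}\phi\,dt=\PP(\omega)^{-1}\big(\tfrac14\Pi\delta xE\hat F(\omega)\big).
\]
For any $j$, multiply the right side by $(\omega+i)^j$. The product, with values in $L^2(I)$, is holomorphic on $\Im\omega>0$ and continuous up to the real axis. It is bounded on the real axis by Proposition~\ref{HF}. By \eqref{pencil}, it is $O((\Im\omega)^{-2})$ for large $|\omega|$.

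Multiply it further by $((\omega-\omega_0)^2-1)^2$ and apply the maximum principle on the rectangles $|\Re\omega-\omega_0|\le1$, $0\le\Im\omega\le1$. This shows that the product is bounded on the closed half-plane. We may therefore move the contour of the inversion formula to the real axis. Thus $\phi$ and its derivatives are square integrable in time on $I$, and $\hat\phi(\omega)$ is outgoing.

\section{Integrated decay and boundedness}\label{phys}
We now prove Theorem~\ref{T2}. By orthogonality and density, it suffices to treat smooth solutions with a single azimuthal number $m$, with constants independent of $m$.

Expand $\hat\phi$ in the basis $Y$, making all choices measurably in $\omega$, and put
\[
\MM[\phi]=\int d\omega\sum_Y\int_I\big(|R_s|^2+|R|^2+\lambda^2\chi|R|^2\big)ds .
\]
We set $\chi=1$ when $\omega^2+|m|^2\le\lambda_0^2$. That range involves only finitely many $m$ and is covered by \eqref{low}. All other frequencies have $\lambda\ge\lambda_0$. So Proposition~\ref{HF} and Plancherel's theorem give, for the forward solutions above,
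\begin{equation}\label{M}
\MM[\phi]\lesssim\int|F|^2+\Big|\Re\int F\,\overline{T\phi}\,\Big| ,
\end{equation}
with integrals taken with the spacetime volume form. The same holds for backward solutions, with the same $\chi$. Indeed, $(t,\varphi)\mapsto(-t,-\varphi)$ is an isometry, and $\bar R$ is then outgoing. If $F$ is supported outside $I_0$, the last term of \eqref{M} can be absorbed.

Choose the collar in (A) and the far region in (B) disjoint from $I_0$. Let $\zeta_1(r)$ equal $1$ near the horizon and be supported in the collar. Let $\zeta_2(r)$ equal $1$ near infinity and be supported where $\tilde g=g$. Let $I$ contain the support of $1-\zeta_1-\zeta_2$ in its interior. By finite time energy estimates, we may assume that $\Sigma_0$ coincides with $\{t=0\}$ over $I$.

Split the data into three parts, supported in $\{\zeta_1=1\}$, in $\{\zeta_2=1\}$ and in the interior of $I$. By Hardy's inequality, each has energy $\lesssim\EE_0=\EE[\phi](0)$. Evolve the first part by the Dirichlet problem in the collar, the second by $\Box_{\tilde g}$ and the third by $\Box_g$. Call the results $\phi_1,\phi_2,\phi_3$. For $\tau\ge0$,
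\[
\phi=\zeta_1\phi_1+\zeta_2\phi_2+\phi_3+\phi_4 ,
\]
where $\phi_4$ has zero data and source $F=-[\Box_g,\zeta_1]\phi_1-[\Box_g,\zeta_2]\phi_2$.

By (A) and (B), the first two terms satisfy \eqref{EB} and \eqref{I1}, and $\int|F|^2\lesssim\EE_0$. Since $F$ is supported in $I\setminus I_0$, \eqref{M} gives $\MM[\phi_4]\lesssim\EE_0$. Here and below we approximate $F$ in $L^2$ by test functions.

Let $\xi(t)$ increase from $0$ to $1$ in a short time interval. Then $\xi\phi_3$ is a forward solution and $(1-\xi)\phi_3$ a backward one. For both, the right side of \eqref{M} is $\lesssim\EE_0$ by the finite time energy estimate. So $\MM[\phi_3]\lesssim\EE_0$.

Applying (A) and (B) to the cutoffs of $\phi_3$ and $\phi_4$ by $\zeta_1$ and $\zeta_2$ completes the proof of \eqref{I1}. It also bounds the energy on $\{\zeta_1=1\}$ and $\{\zeta_2=1\}$.

Since $|\omega|\gtrsim\lambda$ whenever $\chi\ne1$, Plancherel's theorem for $\xi\phi_3+\phi_4$ gives
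\[
\int_{\tau\ge0}1_{I_0}|\pa\phi|^2\lesssim\EE_0+\int_{\tau\ge0}1_{I_0}|T\phi|^2 .
\]
Thus \eqref{I2} follows from \eqref{I1} for $\phi$ and $T\phi$.

It remains to bound the energy of $\psi=\phi_3+\phi_4$ in the middle region. For this we use the frequency partition of~\cite{DRSR}. Sort the frequencies according to the position of $s_0$, assigning those with $\chi=1$ arbitrarily. This gives a finite decomposition $\psi=\sum\psi_j$ such that $\MM[\psi_j]\le\MM[\psi]$ controls all first derivatives of $\psi_j$ on $I\setminus I_j$, where $I_j\subset I_0$ is a short interval.

If $I_j$ is short enough, we can modify the coefficients of $Z$ to obtain a field $Z_j$ which is timelike on $I$ and Killing on $I_j$. Let $\zeta(r)$ be supported in the interior of $I$ and equal $1$ on the support of $1-\zeta_1-\zeta_2$. Apply the $Z_j$-energy identity to $\zeta\psi_j$ from $\tau=-\infty$. Its bulk term vanishes on $I_j$. The source $\Box_g(\zeta\psi_j)$ vanishes on $I_0$ and has squared $L^2$ norm $\lesssim\EE_0$. Hence $\EE[\zeta\psi_j](\tau)\lesssim\EE_0$ for every $\tau$. Summing over $j$ proves \eqref{EB}.\qed

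\section{Pointwise estimates}\label{pwise}
Let $\Sigma_\tau$ end at null infinity. For a large $\rho_0$, put
\[
\EE_p[\phi](\tau)=\int_{\Sigma_\tau\cap\{\rho\ge\rho_0\}}\rho^p\big|(\pa_t+\pa_\rho)(\rho^{(d-1)/2}\phi)\big|^2d\rho\,d\sigma_{S^{d-1}} .
\]
The weighted identities of~\cite{DR} hold here for $p=1,2$; see~\cite{Sch,Mos} for higher dimensions. The bulk errors caused by the $O(\rho^{-3})$ part of the metric are $O(\rho^{p-4})(|\pa\phi|^2+\rho^{-2}|\phi|^2)$, so they are controlled by \eqref{I1}. The boundary errors are controlled by \eqref{EB}. Adding \eqref{I2} to the identity for $p=1$, we get
\begin{equation}\tag{p-WE-MP}
\begin{aligned}
\EE_2[\phi](\tau_2)+\int_{\tau_1}^{\tau_2}\EE_1[\phi]\,d\tau&\lesssim\big(\EE_2[\phi]+\EE[\phi]\big)(\tau_1),\\
\EE_1[\phi](\tau_2)+\int_{\tau_1}^{\tau_2}\EE[\phi]\,d\tau&\lesssim\big(\EE_1[\phi]+\EE[\phi]+\EE[T\phi]\big)(\tau_1).
\end{aligned}
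\end{equation}
The second line and \eqref{EB} give $\tau^{-1}$ decay for $\EE[\phi]$ and $\EE[T\phi]$. The first line gives the same rate for $\EE_1[\phi]$ along a dyadic sequence. Using the second line again, we conclude that
\[
\EE[\phi](\tau)\le C\tau^{-2}\sum_{j=0}^2\big(\EE_2[T^j\phi]+\EE[T^j\phi]\big)(0).
\]

For smooth data vanishing at large $r$, this bound applies to all $T$ and $\Phi_i$ derivatives of $\phi$. These fields have timelike span for $r>r_+$, so elliptic estimates control the remaining derivatives there. At the horizon one uses the red-shift commutation of~\cite[Theorem 7.2]{lect}. The inequalities of Hardy and Sobolev then give $|\phi|\le C\tau^{-1}$ on every region $r_+\le r\le r_0$, with $C$ depending on $r_0$ and the data.

\section{Discussion}\label{disc}
The current $Q$ is related to familiar multipliers. At large $r$, its main term is the square of the outgoing derivative with the weight of the $p=1$ identity of~\cite{DR}. Near the horizon it carries the weight $\delta^{-1}$ of the red-shift estimate. The condition \eqref{conv} allows the two to be joined with no error term.

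The closest earlier argument is Hintz's proof of mode stability for Kerr--de Sitter~\cite{HKdS}. It also avoids Whiting's transformation, by comparing the signs of $\Re(\bar RR_s)$ given by monotone currents on the two sides of the zero of $w$. Its currents are built on the principal null phase, and there is a single separation constant. The use of $\sqrt q$ itself is in the tradition of Hartman's work on the monotonicity of $|R|^2$~\cite{Har}. Lemma~\ref{structure} is what lets us handle arbitrarily many separation constants at once. The treatment of high frequencies follows the ideas of~\cite{DRSR}, and deformation in the rotation parameters is used in both~\cite{DRSR} and~\cite{HKdS}.

We have not treated the whole subextremal range, and we do not claim that \eqref{range} is optimal. It enters through the bound $\theta_\alpha\ge\frac12$, and the assumption $D\ge6$ enters mainly through \eqref{nu}. Nothing is asserted about gravitational perturbations.

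\section{Refinements: massive fields}\label{mass}
On Kerr, a mass term can produce growing modes~\cite{SRKG}. In the present setting it cannot.

\begin{theorem}
Theorem~\ref{T1} holds for $\Box_g-\mathfrak m^2$, for every $\mathfrak m>0$. Here $\omega^2$ is replaced by $\omega^2-\mathfrak m^2$ in the definition of $\mathcal R_0(\omega)$.
\end{theorem}
\begin{proof}
The mass replaces $\omega^2$ by $\omega^2-\mathfrak m^2$ in $\mathcal V$, and hence $B$ by $B-\mathfrak m^2$. The proof of Lemma~\ref{inner} holds with $A=x(\Lambda+\mathfrak m^2)$, since it uses only lower bounds for $A$, $A'$ and $A'+A''$. The proof of Lemma~\ref{outer} uses only derivatives of $B$ and upper bounds for $B$, so it is unchanged.

Proposition~\ref{real} therefore holds for $\omega^2>\mathfrak m^2$. If $\omega^2\le\mathfrak m^2$, then $R=O(r^{2-d})$ and $J=0$, so $R=0$ unless $k_+=0$. In that case $q\le0$ by Lemma~\ref{outer}, and again $R=0$.

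In Section~\ref{upper}, the mass term is absorbed in (A) by the Poincar\'e inequality in a thin collar. It contributes with the favourable sign to the $K$-energy, to $-\Im\mathfrak q(u,wu)$ and to $A_2$. The deformation argument thus applies as before.
\end{proof}

\end{document}
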